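\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\one}{\mathbf 1}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\p}{\mathfrak p}
\renewcommand{\a}{\mathfrak a}
\renewcommand{\b}{\mathfrak b}
\renewcommand{\d}{\,\mathrm d}

\begin{document}
\title{On square-root cancellation for Hecke eigenvalues along binary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

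\begin{abstract}
We prove square-root cancellation in smoothed sums of the eigenvalues of non-real Hecke characters of real quadratic fields along the irreducible forms $c_1X^3-c_2Y^3$, with polynomial dependence on all parameters. This cancellation was conjectured, with stronger uniformity, in Merikoski's work on primes of the form $aX^2+bY^3$. For a general $\GL(2)$ newform and an irreducible binary cubic form we obtain an asymptotic formula whose main term, of size $B^{3/2}$ for a sum of $B^2$ terms, is an automorphic period. The proof combines cubic base change, the Kirillov model, and the equidistribution of closed horocycles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorems of Friedlander and Iwaniec on primes $X^2+Y^4$ \cite{FI} and of Heath-Brown on primes $X^3+2Y^3$ \cite{HB} use a factorization of the polynomial over a number field. For $aX^2+bY^3$, which has no such factorization, Merikoski \cite{Mer} has reduced the counting of prime values to cancellation in sums of Hecke eigenvalues along binary cubic forms. Grimmelt, Merikoski, Pandey, and Pascadi \cite{GMPP} have since carried out a related argument unconditionally for $n^2+h$, with $h$ running over an interval. In this paper we estimate the sums along cubic forms themselves.

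Let $d>1$ be a fundamental discriminant and let $R_d$ be the regulator of $\Q(\sqrt d)$. As in \cite{Mer}, we consider the unramified Hecke characters $\psi=\chi\xi^\ell$, where $\chi$ is a class group character, $\ell\in\Z$, and $\xi^\ell((z))=|z/z^\sigma|^{i\pi\ell/R_d}$ on principal ideals. Their eigenvalues are $\lambda_\psi(n)=\sum_{\Nm\a=n}\psi(\a)$. All Hecke eigenvalues are extended by zero to rational numbers which are not positive integers. The main part of Merikoski's Conjecture $\mathrm C_a(\eps)$ asserts that for $\psi\neq1$
\begin{equation}\label{eq:conj}
\sum_{y_1\le B_1,\ y_2\le B_2}\lambda_\psi\bigl(\tfrac1a|c_1y_1^3-c_2y_2^3|\bigr)\ll\max\{B_1^2,B_2^2,c_1^2,c_2^2,d,\ell^2\}^{\eps}(B_1+B_2).
\end{equation}
It is applied there to smoothly weighted sums with $B_1\asymp B_2$. For such sums we obtain the conjectured square-root cancellation.

\begin{theorem}\label{thm:main}
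There is an absolute constant $A$ such that the following holds. Let $a,c_1,c_2$ be positive integers with $c_1/c_2$ not a rational cube, and let $\psi=\chi\xi^\ell$ satisfy $\psi^2\neq1$. Let $w$ be a smooth function supported in $[-1,1]^2$. Then for all $B\ge1$ and $\eps>0$
\[
\sum_{y\in\Z^2}\lambda_\psi\bigl(\tfrac1a|c_1y_1^3-c_2y_2^3|\bigr)\,w(\tfrac yB)\ll_\eps\bigl(ac_1c_2d(1+|\ell|)\bigr)^A\|w\|_{C^A}\,B^{1+\eps}.
\]
\end{theorem}

The argument is not limited to these eigenvalues. Let $f$ be a holomorphic or Maass cuspidal newform with nebentypus $\omega$, whose normalized eigenvalues satisfy
\begin{equation}\label{eq:theta}
|\lambda(n)|\le\tau(n)n^{\theta},\qquad 0\le\theta\le 7/64,
\end{equation}
where $\tau$ is the divisor function. We may take $\theta=0$ for holomorphic and dihedral forms, and $\theta=7/64$ in general \cite{Kim}. Let $C\in\Q[X,Y]$ be an irreducible binary cubic form. We call $(f,C)$ \emph{exceptional} if $C$ has Galois group $S_3$ and $f$ is a twist of the newform attached to the two-dimensional representation of this Galois group.

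\begin{theorem}\label{thm:asymp}
Suppose that $(f,C)$ is not exceptional, and let $w$ be a smooth function supported in $[-1,1]^2$. There is a constant $\kappa=\kappa(f,C,w)$ such that for $B\ge1$
\[
\sum_{y\in\Z^2}\lambda(|C(y)|)\,w(\tfrac yB)=\kappa B^{3/2}+O_{f,C,w,\eps}(B^{1+\theta+\eps}).
\]
We have $\kappa=0$ if $\omega^3$ is not principal, and also if $f$ is holomorphic and $C$ has positive discriminant.
\end{theorem}

The constant $\kappa$ is a convergent sum of twisted triple product periods, of the kind studied by Prasad \cite{Pra} and Ichino \cite{Ich}. It is absent from Theorem \ref{thm:main} because the nebentypus $(\frac d\cdot)$ is quadratic. For sharp cut-offs we get the exponent $3/2$.

\begin{theorem}\label{thm:sharp}
Suppose that $(f,C)$ is not exceptional. Then uniformly for $B_1,B_2\ge2$ and $\alpha\in\R^2$
\[
\sum_{1\le y_1\le B_1,\ 1\le y_2\le B_2}\lambda(|C(y)|)\,e(\alpha\cdot y)\ll_{f,C}(B_1+B_2)^{3/2}\log B_1\log B_2 .
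\]
In the setting of Theorem \ref{thm:main} the implied constant is $O((ac_1c_2d(1+|\ell|))^A)$.
\end{theorem}

Thus, in that setting, \eqref{eq:conj} holds as stated for every $\eps>1/4$ whenever $a,c_1,c_2,d,|\ell|\le(B_1+B_2)^{\delta}$, for some $\delta=\delta(\eps)>0$.

Along quadratic polynomials, power savings are due to Blomer \cite{Blo}. For the divisor function, asymptotic formulas were proved by Greaves \cite{Gre} for binary cubic forms and by Daniel \cite{Dan} for binary quartic forms, and Leung and Pandey \cite{LP} have obtained a power saving for $X^4+Y^4$. These arguments open the divisor function as a convolution. For cusp forms along polynomials of higher degree, Woo \cite{Woo} has obtained logarithmic savings by estimating the sum of the absolute values.

Our results fall short of making the theorems on primes in \cite{Mer} unconditional. The Type II sums there require $c_1,c_2,\sqrt d$ to be larger than $B^{1/2}$, whereas Theorem \ref{thm:main} is non-trivial only when they are at most a small power of $B$. We also do not treat real characters $\psi$, for which $\lambda_\psi$ is a convolution of two Dirichlet characters.

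\subsection{Applications}
For an elliptic curve $E/\Q$ with $L(E,s)=\sum a_E(n)n^{-s}$ and any irreducible $C\in\Z[X,Y]$ of positive discriminant, modularity and Theorem \ref{thm:asymp} give
\[
\sum_{y\neq0}\frac{a_E(|C(y)|)}{|C(y)|^{1/2}}\,w(\tfrac yB)\ll B^{1+\eps}.
\]

The values of $C$ are also equidistributed within each genus of binary quadratic forms, with a square-root error term. Let $D<0$ be a fundamental discriminant and let $C$ be irreducible with $D\operatorname{Disc}(C)$ not a square. Let $r_1,r_2$ be the representation functions of two positive definite forms of discriminant $D$ in the same genus. Then $r_1-r_2$ is a linear combination of the eigenvalues of the non-real class group characters. These belong to non-exceptional newforms of weight one and nebentypus $(\frac D\cdot)$, so that
\[
\sum_{y\neq0}r_1(|C(y)|)\,w(\tfrac yB)=\sum_{y\neq0}r_2(|C(y)|)\,w(\tfrac yB)+O(B^{1+\eps}).
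\]

\subsection{Overview}
In this informal sketch we ignore the ramified primes and suppose that the cubic field $K$ defined by $C$ is totally real.

\subsubsection{Base change}
Up to a constant, $C$ is the norm form of $K$ restricted to the plane $\Tr\nu=0$. For primitive $y$ we have $\lambda(|C(y)|)=\lambda_K(\nu)$, where $\lambda_K$ denotes the eigenvalues of the base change of $f$ to $K$. This is a Hilbert modular form $\varphi(z_1,z_2,z_3)$, and the condition $\Tr\nu=0$ picks out the constant term of its restriction to the diagonal:
\[
\sum_{\Tr\nu=0,\ |\nu|\asymp B}\lambda_K(\nu)\approx B^{3/2}\int_0^1\varphi(z,z,z)\d x,\qquad z=x+i/B.
\]
Since $\varphi$ is bounded, the sum is $O(B^{3/2})$. Diagonal restriction goes back to Hecke and Siegel. For $K=\Q^3$ the left-hand side is a triple correlation, of the type studied in \cite{HKLW}.

\subsubsection{Closed horocycles}
The integral is an average over a closed horocycle of length $B$. By the Eisenstein series method of Zagier \cite{Zag} and Sarnak \cite{Sar}, it equals the mean of $\varphi(z,z,z)$ up to $O(B^{-1/2})$. To prescribe the weight $w$ we choose $\varphi$ through its Kirillov model, as in \cite{BH,Ven}.

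Imprimitive $y$, and $y$ close to a real or $p$-adic zero of $C$, lead to translates of $\varphi$ whose restrictions have large level $m$. We need the error term $(m/B)^{1/2}$, and any larger power of $m$ would lose a power of $B$. We get it by bounding the constant term in $L^2$ and then applying a Sobolev inequality in two dimensions. Even so, the obvious expansion of $\lambda(\Nm\nu)$ in terms of $\lambda_K$ contributes an error $Bp^{-1/2}$ for each prime $p$. A second use of the condition $\Tr\nu=0$ improves this to $B/p$, which is just enough.

\section{Binary cubic forms and base change}\label{sec:cubic}

\subsection{Cubic fields}
Let $\eta$ be a root of $P(T)=C(T,1)$ and let $K=\Q(\eta)$, with ring of integers $O$ and discriminant $D_K$. Put $V=\{\nu\in K:\Tr\nu=0\}$. By Euler's identities, $1/P'(\eta)$ and $-\eta/P'(\eta)$ form a basis of $V$. Multiplying both by a suitable integer, we obtain $e_1,e_2\in V\cap O$ and a positive integer $c$ with
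\begin{equation}\label{eq:norm}
|\Nm\nu(y)|=c\,|C(y)|,\qquad\nu(y):=y_1e_1+y_2e_2.
\end{equation}
We let $\LL=\Z e_1+\Z e_2$.

We write $\A$ and $\A_K$ for the adeles of $\Q$ and $K$, and $\|\cdot\|$ for the idele norm on $\A_K^\times$. At an infinite place $|x_v|$ is the ordinary absolute value. We put $K_p=K\otimes\Q_p$, $O_p=O\otimes\Z_p$, $K_\infty=K\otimes\R$, and
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \mathsf a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix}.
\]

\subsection{Base change}
Let $\pi$ be the unitary automorphic representation generated by $f$. We also write $\omega$ for its central character.

\begin{lemma}\label{le:bc}
Suppose that $(f,C)$ is not exceptional. There is a cuspidal representation $\Pi$ of $\GL_2(\A_K)$, with central character $\omega\circ\Nm$, which has the following property for all but finitely many $p$.
\begin{equation}\label{eq:satake}
\begin{gathered}
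\text{If $\pi_p$ has Satake parameters $\alpha,\beta$ and $\Nm\p=p^k$,}\\
\text{then $\Pi_\p$ is unramified with Satake parameters $\alpha^k,\beta^k$.}
\end{gathered}
\end{equation}
If $K$ is totally real, then $\Pi_v\cong\pi_\infty$ at every infinite place.
\end{lemma}

\begin{proof}
Suppose first that $\pi$ is induced from a Hecke character $\psi\ne\psi^\sigma$ of a quadratic field $E$. Let $\Pi$ be induced from the character $\psi\circ\Nm_{KE/E}$ of $KE$ \cite[\S12]{JL}. It has the required local components, and it is cuspidal unless $\psi/\psi^\sigma$ is trivial on the norms from $KE$. By class field theory this would force $KE/E$ to be cyclic, with $\psi/\psi^\sigma$ one of its cubic characters. Since $\sigma$ inverts this character, $KE/\Q$ would be an $S_3$-extension. Moreover, $\psi\cdot(\psi/\psi^\sigma)$ would be $\sigma$-invariant and so come from $\Q$. Then $(f,C)$ would be exceptional.

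If $\pi$ is not dihedral, an automorphic $\Pi$ satisfying \eqref{eq:satake} for almost all $p$ exists by Langlands \cite{Lan} when $K/\Q$ is Galois, and by Jacquet, Piatetski-Shapiro, and Shalika \cite{JPSS} otherwise. The Galois closure $\widetilde K$ is reached from both $\Q$ and $K$ by cyclic extensions. By strong multiplicity one, the resulting base changes of $\pi$ and $\Pi$ to $\widetilde K$ agree. The first is cuspidal by \cite{Lan}, and hence $\Pi$ is cuspidal. Cyclic base change is compatible with the local lifts at all places, which gives the last claim. The central character is determined by \eqref{eq:satake}.
\end{proof}

We fix a positive integer $q$ divisible by $30$, $c$, $D_K$, the index $[V\cap O:\LL]$, the level of $f$, and the conductor of $\Pi$, and such that \eqref{eq:satake} holds for all $p\nmid q$. We let $Q\ge q$ be an upper bound for the absolute values of the conjugates of $e_1,e_2$ and of the Casimir eigenvalues of $\Pi$ at infinity. From now on implied constants are absolute unless indicated otherwise.

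In the setting of Theorem \ref{thm:main} we have $\psi^\sigma=\psi^{-1}\neq\psi$. Thus $\lambda_\psi$ belongs to a Maass newform of level $d$, nebentypus $(\frac d\cdot)$, and spectral parameter $\pi\ell/R_d\ll|\ell|$. We take
\[
C=(c_1X^3-c_2Y^3)/a,\qquad e_1=(c_1^2c_2)^{1/3},\qquad e_2=-(c_1c_2^2)^{1/3},\qquad c=ac_1c_2.
\]
The pair is not exceptional, since the quadratic subfield of $\widetilde K$ is $\Q(\sqrt{-3})\ne\Q(\sqrt d)$. The order $\Z+\LL$ has discriminant $-27c_1^2c_2^2$. The conductor of $\Pi$ is the relative discriminant of $K(\sqrt d)/K$, which divides $d$. We may therefore choose
\begin{equation}\label{eq:Q}
q=810\,a\,c_1^2c_2^2\,d,\qquad Q\ll q(1+\ell^2).
\end{equation}

\section{Lemmas}

The first lemma is the form of horocycle equidistribution that we need. The important point is that the constant does not depend on the level. Let $G=\SL_2(\R)$ and $N=\{n(x):x\in\R\}$. We identify $N\backslash G$ with $\R^2\setminus\{0\}$ through the bottom row, and we normalize Haar measure to be $\mathrm dx$ times Lebesgue measure on $\R^2$.

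\begin{lemma}\label{le:constant}
Let $r\ge3$ and let $\Gamma\subseteq\Gamma(r)$ be a congruence subgroup containing $n(r)$. Let $\Psi$ be a bounded continuous function of mean zero on $\Gamma\backslash G$, and put
\[
\Psi_N(g)=\frac1r\int_0^r\Psi(n(x)g)\d x.
\]
Then
\[
r\int_{N\backslash G}|\Psi_N|^2\ll\int_{\Gamma\backslash G}|\Psi|^2\ll[\SL_2(\Z):\Gamma]\,\sup|\Psi|^2 .
\]
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(N\backslash G)$ be right $\mathrm{SO}(2)$-finite, and let $E_\phi(g)=\sum_{\gamma\in(\Gamma\cap N)\backslash\Gamma}\phi(\gamma g)$. Let $E_\phi^0$ be $E_\phi$ minus its mean. By unfolding,
\[
r\int_{N\backslash G}\Psi_N\overline\phi=\langle\Psi,E_\phi\rangle=\langle\Psi,E^0_\phi\rangle.
\]
By duality it suffices to show that $\|E^0_\phi\|_2^2\ll r\int|\phi|^2$. Different weights are orthogonal, so we may assume that $\phi$ has a single weight $k$.

The Eisenstein series of weight $k$ for the cusp $\infty$ has constant term $y^s+c_k(s)y^{1-s}$ at that cusp. We use the inner product formula for incomplete Eisenstein series (see \cite{Bor} or \cite[\S\S3--4]{GJ}), with the contour moved to $\Re s=1/2$. The residues give the projection of $E_\phi$ to the residual spectrum, which for a congruence subgroup consists of the constants. Therefore
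\[
\|E^0_\phi\|_2^2\ll r\int_{\R}\Bigl(|\widetilde\phi(\tfrac12+it)|^2+|c_k(\tfrac12+it)\,\widetilde\phi(\tfrac12+it)\,\widetilde\phi(\tfrac12-it)|\Bigr)\d t,
\]
where $\widetilde\phi(s)=\int_0^\infty\phi(y)y^{-s-1}\d y$ in the Iwasawa coordinate $y$. Since $c_k(\frac12+it)$ is an entry of the unitary scattering matrix, it has absolute value at most $1$. The claim follows from Cauchy--Schwarz and Plancherel.
\end{proof}

We also need two standard facts from the geometry of numbers, uniformly in the cubic field.

\begin{lemma}\label{le:geom}
\emph{(i)} For $x\in\A_K^\times$, the number of $\nu\in K^\times$ with $|\nu|_v\le|x_v|_v$ at all places is $O(\|x\|)$.

\emph{(ii)} Every $g\in\GL_2(\A_K)$ can be written as $\gamma z\,n(x)\mathsf a(y)k$ with $\gamma\in\GL_2(K)$, $z$ central, $k$ in the standard maximal compact subgroup, and $\|y\|\gg|D_K|^{-1}$.
\end{lemma}

\begin{proof}
For (i) we may assume that $\|x\|\ge1$, by the product formula. Cut the archimedean box into $O(\|x\|)$ cells whose diameter at each $v\mid\infty$ is less than $|x_v|\,\|x\|^{-1/3}$. By the product formula applied to differences, each cell contains at most one $\nu$.

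For (ii), Minkowski's theorem gives a non-zero row $\rho\in K^2$ for which the adelic norm satisfies $\|\rho g\|^2\ll|D_K|\,\|\det g\|$. Choose $\gamma^{-1}$ with bottom row $\rho$ and apply the Iwasawa decomposition to $\gamma^{-1}g$. Then $\|y\|=\|\det g\|/\|\rho g\|^2$.
\end{proof}

Finally, we recall the Kirillov model (see \cite{JL} and \cite[\S3]{JS}). We use the additive character $e\circ\Tr$ of $K\backslash\A_K$, where $e$ is the standard character of $\Q\backslash\A$, with $e(x)=e^{2\pi ix}$ on $\R$. A smooth vector $\varphi\in\Pi$ has the expansion
\begin{equation}\label{eq:fourier}
\varphi(n(x)g)=\sum_{\nu\in K^\times}e(\Tr\nu x)\,W(\mathsf a(\nu)g).
\end{equation}
At each place a local Whittaker function $W_v$ is determined by its Kirillov function $y\mapsto W_v(\mathsf a(y))$, and the following hold.
\begin{enumerate}
\item[(K1)] Every function in $C_c^\infty(K_v^\times)$ is a Kirillov function.
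\item[(K2)] The norm of the Kirillov function in $L^2(K_v^\times,\mathrm d^\times y)$ is $\GL_2(K_v)$-invariant.
\item[(K3)] At a finite place there is a newvector \cite{Cas}, fixed by the principal congruence subgroup whose level is the conductor. After a dilation by a generator of the local different, its Kirillov function is $\Nm\p^{-j/2}$ times the $j$th coefficient of the local $L$-factor on elements of valuation $j$.
\end{enumerate}

\section{Set-up and arithmetic information}

Let $K_q=\prod_{p\mid q}K_p$ and $U=\prod_{p\mid q}(1+qO_p)$, and put $\mathcal U=\prod_{p\mid q}\Z_p^\times$. For $x\in\A_K^\times$ let $\lambda_K(x)$ be the Hecke eigenvalue of $\Pi$ at the part of the ideal of $x$ prime to $q$. It is zero if that part is not integral.

A \emph{test function} is a smooth function $\Phi$ on $K_\infty$ supported on $1/2\le|x_v|\le2$ for all $v\mid\infty$. For such a function we define
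\[
F_\Phi(x)=\Phi(x_\infty)\one_U(x_q)\lambda_K(x),\qquad x\in\A_K^\times.
\]
We identify a real number $Y>0$ with the idele equal to $Y$ at the infinite places and to $1$ elsewhere.

An idele $t$ is \emph{admissible} if it is integral at all finite places and $t_v\in(0,1]$ at all infinite places. We measure its level by $m(t)=m_\infty(t)\prod_pm_p(t)$. Here $m_\infty(t)=\max_{v\mid\infty}t_v^{-1}$, and $m_p(t)=1$ if $t_p\in O_p^\times$. Otherwise $m_p(t)=2p^j$, where $j$ is least with $p^j\in t_pO_p$. Note that
\begin{equation}\label{eq:m}
m_\infty(t)\le\|t_\infty\|^{-1},\qquad m_p(t)\le2\|t_p\|^{-1}.
\end{equation}

The theorems follow from two propositions, which are proved in Sections \ref{sec:dec} and \ref{sec:horo}.

\begin{proposition}[Decomposition]\label{prop:dec}
Let $w$ be smooth and supported in $[-1,1]^2$, and put $Z=1+2Q$. There are a countable set $\TT$ of admissible ideles, coefficients $b(t)$, and test functions $\Phi_t$ with $\|\Phi_t\|_{C^J}\ll_JQ^{O(J)}\|w\|_{C^J}$ for all $J$, with the following properties.

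\emph{(i)} For all $B>0$ and $y\in\Q^2\setminus\{0\}$,
\[
\one_{y\in\Z^2}\,\lambda(|C(y)|)\,w(\tfrac yB)=\sum_{t\in\TT}b(t)F_{\Phi_t}\Bigl(\frac{\nu(y)}{tZB}\Bigr).
\]
For each $B$ only finitely many pairs $(y,t)$ give a non-zero term.

\emph{(ii)} For $\theta<\sigma\le1/2$,
\[
\sum_{t\in\TT}|b(t)|\,\|t\|^{1/2}m(t)^{1/2-\sigma}\ll_{\sigma-\theta}q^4.
\]

\emph{(iii)} For each $u\in\mathcal U$ there is a permutation $t\mapsto t'$ of $\TT$ with $t'\in utU$, $b(t')=b(t)$, and $\Phi_{t'}=\Phi_t$.
\end{proposition}

\begin{proposition}[Sums over trace zero elements]\label{prop:horo}
There is an absolute constant $J$ such that the following holds. Let $\Phi$ be a test function, let $t$ be admissible, and put $M=Q^{J}\|\Phi\|_{C^J}$. For $Y>0$ and $x\in K_\infty$ define
\[
S(Y,x)=\|t\|^{-1/2}Y^{-3/2}\sum_{\nu\in V\setminus\{0\}}F_\Phi\Bigl(\frac\nu{tY}\Bigr)e(\Tr\nu x).
\]

\emph{(i)} We have $S(Y,x)\ll M$.

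\emph{(ii)} There is a number $\PP(\Phi,t)\ll M$, independent of $Y$, such that
\[
S(Y,0)=\PP(\Phi,t)+O\bigl(M\,(m(t)/Y)^{1/2}\bigr).
\]

\emph{(iii)} For $u\in\mathcal U$ and $t'\in u^2tU$ we have $\PP(\Phi,t')=\omega(u)^{-3}\PP(\Phi,t)$. If $f$ is holomorphic and $K$ is totally real, then $\PP(\Phi,t)=0$.
\end{proposition}

\section{Proof of Proposition \ref{prop:dec}}\label{sec:dec}

Write $\nu=\nu(y)\in V\setminus\{0\}$. By \eqref{eq:norm} and multiplicativity,
\[
\one_{y\in\Z^2}\,\lambda(|C(y)|)=\prod_p\ell_p(\nu),\qquad\ell_p(\nu):=\one_{\nu\in\LL\otimes\Z_p}\,\lambda\bigl(p^{v_p(\Nm\nu/c)}\bigr).
\]
We expand each factor, and the weight $w$, separately. In each case we also bound the corresponding local factor of the sum in (ii).

\subsection{The primes $p\nmid q$}
Here $\LL\otimes\Z_p$ consists of all trace zero elements of $O_p$. Let $\alpha,\beta$ be the Satake parameters of $\pi_p$. On integral ideals with $\Nm\a=p^k$ define the completely multiplicative functions $g_\alpha(\a)=\alpha^k$ and $g_\beta(\a)=\beta^k$. By \eqref{eq:satake} we have $\lambda_K=g_\alpha*g_\beta$ on these ideals, so that $g_\alpha=\lambda_K*\mu g_\beta$ and $g_\beta=\lambda_K*\mu g_\alpha$. Since $\lambda(p^k)=(\alpha^{k+1}-\beta^{k+1})/(\alpha-\beta)$, we get
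\begin{equation}\label{eq:conv}
\lambda(\Nm\a)=\sum_{\b\mid p}\mu(\b)h(\b)\lambda_K(\a/\b),\qquad h(\b)=\frac{\alpha\beta^k-\beta\alpha^k}{\alpha-\beta}\quad\text{for }\Nm\b=p^k.
\end{equation}
The values of $h(\b)$ for $k=0,1,2,3$ are $1$, $0$, $-\alpha\beta$, $-\alpha\beta\lambda(p)$. With these values the identity also holds for $\alpha=\beta$, by continuity.

Now let $\a$ be the $p$-part of $(\nu)$. Suppose that $\Nm\b=p^2$, so that $(p)=\b\p$ with $\Nm\p=p$. We claim that
\begin{equation}\label{eq:trace}
\lambda_K(\a/\b)=\lambda(p)\lambda_K(\a/p)-\alpha\beta\,\lambda_K(\a/p\p).
\end{equation}
If $\b\nmid\a$, both sides vanish. If $\b\mid\a$, then $0=\Tr\nu\equiv\nu\pmod\p$. Hence $p\mid\a$, and \eqref{eq:trace} is the Hecke relation at $\p$ for the integral ideal $\a/p$.

Inserting \eqref{eq:trace} into \eqref{eq:conv}, and using \eqref{eq:theta} and $|\alpha\beta|=1$, we obtain
\begin{equation}\label{eq:good}
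\ell_p(\nu)=\lambda_K(\a)+b_p\,\lambda_K(\a/p)+\sum_{\Nm\p=p}b_\p\,\lambda_K(\a/p\p),\qquad|b_p|\le8p^\theta,\quad|b_\p|\le1.
\end{equation}
The coefficients do not depend on $\nu$, and both sides vanish if $\a$ is not integral.

Let $\TT_p\subset K_p^\times$ consist of $1$, $p$, and a generator of each $p\p$ with $\Nm\p=p$, with the coefficients in \eqref{eq:good}. For $t_p=p$ we have $\|t_p\|=p^{-3}$ and $m_p=2p$. For a generator of $p\p$ we have $\|t_p\|=p^{-4}$ and $m_p=2p^2$. The local factor of the sum in (ii) is therefore
\[
1+O(p^{-1-\sigma+\theta}+p^{-1-2\sigma}),
\]
and the product over $p\nmid q$ is $O_{\sigma-\theta}(1)$.

\subsection{The primes $p\mid q$}
Let $\LL_q=\prod_{p\mid q}\LL\otimes\Z_p$. From each coset of $U$ in $K_q^\times$ which meets $\LL_q$ choose one representative in $\LL_q$, and let $\TT_q$ be the set of these. If $t\in\TT_q$ and $\nu\in V\cap tU$, then $(\nu-t)/q$ is integral and has trace zero. Since $[V\cap O:\LL]$ divides $q$, we get $\nu\in\LL_q$. Hence
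\begin{equation}\label{eq:bad}
\prod_{p\mid q}\ell_p(\nu)=\sum_{t\in\TT_q}\lambda\bigl(\|t\|^{-1}/c\bigr)\one_U(\nu/t).
\end{equation}

At most $q^3$ elements of $\TT_q$ generate a given ideal. By \eqref{eq:theta} and \eqref{eq:m}, the local factor of the sum in (ii) is at most
\[
q^3\prod_{p\mid q}\Bigl(2\sum_{\a\mid p^\infty}\tau(\Nm\a)(\Nm\a)^{\theta-\sigma}\Bigr)=q^3\prod_{p\mid q}O_{\sigma-\theta}(1)\ll_{\sigma-\theta}q^4.
\]
Multiplication by $u\in\mathcal U$ preserves $\LL_q$ and $\|t\|$. It therefore permutes the cosets in \eqref{eq:bad} without changing their coefficients.

\subsection{The infinite places}
Fix a smooth function $w_0$ supported in $[-1,1]$ with $w_0(0)=1$. Define $\widetilde w$ on $K_\infty$ by
\[
\widetilde w\bigl((z_0+z_1e_1+z_2e_2)/Z\bigr)=w_0(z_0)w(z_1,z_2),\qquad z_i\in\R.
\]
Then $w(y/B)=\widetilde w(\nu/ZB)$, and $\widetilde w$ is supported on $|x_v|\le1$. The basis $1,e_1,e_2$ has conjugates bounded by $Q$ and a non-zero integer discriminant. By Cramer's rule, $\|\widetilde w\|_{C^J}\ll_JQ^{O(J)}\|w\|_{C^J}$.

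Fix a smooth $\rho$ supported in $[1/2,2]$ with $\sum_{j\in\Z}\rho(2^jx)=1$ for $x>0$. Let $\TT_\infty$ be the set of $t\in K_\infty^\times$ with every $t_v\in\{1,\frac12,\frac14,\dots\}$. Then
\begin{equation}\label{eq:arch}
w(\tfrac yB)=\sum_{t\in\TT_\infty}\Phi_t\Bigl(\frac{\nu}{tZB}\Bigr),\qquad\Phi_t(x)=\widetilde w(tx)\prod_{v\mid\infty}\rho(|x_v|).
\end{equation}
The $\Phi_t$ are test functions with the required derivative bounds. By \eqref{eq:m}, the local factor of the sum in (ii) is at most $\sum_{t\in\TT_\infty}\|t\|^\sigma\ll_{\sigma-\theta}1$.

\subsection{Conclusion}
Let $\TT$ be the set of ideles with components in $\TT_\infty$, $\TT_q$, and the $\TT_p$, where $t_p=1$ for almost all $p$. Let $b(t)$ be the product of the local coefficients and put $\Phi_t=\Phi_{t_\infty}$. Multiplying \eqref{eq:good}, \eqref{eq:bad}, and \eqref{eq:arch} gives the identity in (i). In a non-zero term $\nu$ is integral with conjugates at most $2ZB$, the ideal of $t$ divides $\nu$, and $t_v\asymp|\nu_v|/ZB$ at infinity. Hence there are finitely many such terms. Part (ii) follows by multiplying the local bounds, and (iii) follows from the invariance of \eqref{eq:bad}. \qed

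\section{Proof of Proposition \ref{prop:horo}}\label{sec:horo}

\subsection{Choice of the automorphic form}
We take the vector $\varphi\in\Pi$ whose Whittaker function satisfies
\begin{equation}\label{eq:W}
W(\mathsf a(y))=\|y\|^{1/2}F_\Phi(y).
\end{equation}
It is spherical at the finite places $v\nmid q$, and its Kirillov function at $v\mid q$ is the indicator of $1+qO_v$. We first control its derivatives and its level.

Let $\mathsf H=\operatorname{diag}(1,-1)$, and let $\mathsf E$ and $\mathsf F$ be the upper and lower nilpotent generators of $\mathfrak{sl}_2$. At a real place $\mathsf E$ acts on Kirillov functions by $2\pi iy$ and $\mathsf H$ acts by $2y\partial_y$. If $\Omega$ is the Casimir eigenvalue, then
\[
\mathsf F=\mathsf E^{-1}(\Omega-\tfrac14\mathsf H^2+\tfrac12\mathsf H).
\]
At a complex place the same formulas hold for the holomorphic and the antiholomorphic copy of $\mathfrak{sl}_2$, with $y$ and $\overline y$ respectively. The centre of the Lie algebra acts trivially, since $\omega$ has finite order. Thus for any monomial $\DD$ of degree $j$ in these generators
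\begin{equation}\label{eq:sob}
\|\DD W_\infty\|_{L^2(K_\infty^\times)}\ll_jQ^{j}\|\Phi\|_{C^{2j}}.
\end{equation}
By (K1), this defines a smooth vector satisfying \eqref{eq:sob} when $\Phi$ is a finite sum of products over the infinite places. The general case follows from \eqref{eq:sob} by approximation.

Let $v\mid q$, with uniformizer $\varpi$ and local different $(\delta)$. The indicator of $1+qO_v$ is a linear combination of functions $\chi\one_{O_v^\times}$, where $\chi$ is a unitary character of $K_v^\times$ of conductor dividing $q$. The conductor of $\Pi_v\otimes\chi^{-1}$ divides $q^3$, and its $L$-factor is the reciprocal of a polynomial of degree at most two. By (K3), the function $\one_{O_v^\times}$ in its Kirillov model is a combination of the translates of the newvector by $\mathsf a(\delta\varpi^i)^{-1}$ for $0\le i\le2$. We have $\delta\varpi^2\mid q^3$. Twisting back by $\chi$, we conclude that $\varphi$ is right invariant under the principal congruence subgroup $\mathcal K(r)\subseteq\GL_2(\widehat O)$ of level
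\[
r:=q^6.
\]

\subsection{Bounding the automorphic form}
We claim that for monomials $\DD$ of degree at most two
\begin{equation}\label{eq:sup}
\sup|\DD\varphi|\ll M_0:=Q^{J_0}\|\Phi\|_{C^{J_0}},
\end{equation}
with $J_0$ absolute. By Lemma \ref{le:geom}(ii) and \eqref{eq:fourier}, it suffices to bound $\sum_{\nu\in K^\times}|W'(\mathsf a(\nu y))|$ for $\|y\|\gg q^{-1}$, where $W'$ is a right translate of $\DD W$ by an element of the maximal compact subgroup. We bound the local Kirillov functions of $W'$.

At a finite place $\p\nmid q$ the function is supported on integral elements. On elements of valuation $j$ it is at most $(j+1)\Nm\p^{-j(1/2-\theta)}\le1$, since $\Nm\p\ge7$.

At the places dividing $q$, the vector $W'$ is still invariant under the normal subgroup $\mathcal K(r)$. Invariance under its upper unipotent elements shows that the function is supported on $r^{-1}\delta^{-1}O_v\subseteq r^{-2}O_v$. It is also constant on cosets of $1+rO_v$. By (K2), the product over $v\mid q$ is therefore at most $r^{3/2}$.

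At infinity, the bounds \eqref{eq:sob} are preserved up to constants by the maximal compact subgroup, by (K2). Multiplication by the coordinates, and the invariant derivatives on $K_\infty^\times$, come from the Lie algebra. Hence Sobolev's inequality on $K_\infty^\times$ gives
\[
|W_\infty'(\mathsf a(z))|\ll Q^{O(1)}\|\Phi\|_{C^{O(1)}}\bigl(1+\max_v|z_v|\bigr)^{-4}.
\]

By Lemma \ref{le:geom}(i), there are $O(qr^6R^3)$ elements $\nu$ for which $\nu y$ lies in the support at the finite places and $\max_{v\mid\infty}|\nu y_v|\le R$. Summing over dyadic $R\ge1$ proves \eqref{eq:sup}.

\subsection{Restriction to $\SL_2(\A)$}
We have $\|\nu/tY\|=\|t\|^{-1}Y^{-3}$. For $z\in\A$ we have $\Tr(\nu z)=z\Tr\nu$. Hence by \eqref{eq:fourier}, \eqref{eq:W}, and orthogonality,
\begin{equation}\label{eq:horo}
S(Y,x)=\int_{\Q\backslash\A}\varphi\bigl(n(z+x)\,\mathsf a(tY)^{-1}\bigr)\d z.
\end{equation}
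Together with \eqref{eq:sup} this proves (i).

For $g\in\SL_2(\A)$ define
\[
\Psi(g)=\varphi(g\,\mathsf a(t)^{-1}),\qquad\PP(\Phi,t)=\int_{\SL_2(\Q)\backslash\SL_2(\A)}\Psi(g)\d g,
\]
using the invariant probability measure. Then $\PP(\Phi,t)\ll M_0$. Let $m_0$ be the least positive integer in the ideal of $t$. Since
\begin{equation}\label{eq:conjugate}
\mathsf a(t)\begin{pmatrix}k_{11}&k_{12}\\k_{21}&k_{22}\end{pmatrix}\mathsf a(t)^{-1}=\begin{pmatrix}k_{11}&tk_{12}\\k_{21}/t&k_{22}\end{pmatrix},
\end{equation}
the function $\Psi$ is right invariant under all $k\in\SL_2(\widehat\Z)$ with $k\equiv1\pmod r$ and $rm_0\mid k_{21}$. By strong approximation we may regard $\Psi$ as a function on $\Gamma\backslash G$ with mean $\PP(\Phi,t)$, where
\begin{equation}\label{eq:index}
\Gamma=\Gamma(r)\cap\Gamma_0(rm_0),\qquad[\SL_2(\Z):\Gamma]\le r^3m_0\prod_{p\mid m_0}(1+\tfrac1p)\le r^3\,\frac{m(t)}{m_\infty(t)}.
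\end{equation}
The central character is trivial on $\R_{>0}$, so that \eqref{eq:horo} becomes
\[
S(Y,0)=\Psi_N(s_Y),\qquad s_Y=\operatorname{diag}(Y^{-1/2},Y^{1/2}).
\]

\subsection{Evaluation of the horocycle integral}
Put $\mathsf F'=\mathsf F/m_\infty(t)$ and $\Psi^0=\Psi-\PP(\Phi,t)$. By \eqref{eq:conjugate}, conjugation by $\mathsf a(t)$ sends the diagonally embedded $\mathsf H$ to itself. It sends $\mathsf F'$ to the element with components $(t_vm_\infty(t))^{-1}\mathsf F$, and these coefficients are at most $1$. By \eqref{eq:sup} we therefore have $\DD\Psi^0\ll M_0$ for every monomial $\DD$ of degree at most two in $\mathsf H,\mathsf F'$. Each $\DD\Psi^0$ has mean zero, by invariance of the measure. Lemma \ref{le:constant} and \eqref{eq:index} give
\begin{equation}\label{eq:L2}
\int_{N\backslash G}|\DD\Psi^0_N|^2\ll r^2M_0^2\,\frac{m(t)}{m_\infty(t)}.
\end{equation}

Consider the two-dimensional group of elements $h(u,v)=\exp(u\mathsf H)\exp(v\mathsf F')$. Since $[\mathsf H,\mathsf F']=-2\mathsf F'$, the vector fields $\mathsf H,\mathsf F'$ written in the coordinates $(u,v)$ do not depend on $t$. Sobolev's inequality in two dimensions therefore gives, with an absolute constant,
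\[
|\Psi_N^0(s_Y)|^2\ll\sum_{\deg\DD\le2}\int_{-1}^1\int_{-1}^1\bigl|\DD\Psi^0_N(s_Yh(u,v))\bigr|^2\d u\d v.
\]
The bottom row of $s_Yh(u,v)$ is $Y^{1/2}e^{-u}(v/m_\infty(t),1)$. This map from $(u,v)$ to $N\backslash G$ is injective, with Jacobian $\asymp Y/m_\infty(t)$. By \eqref{eq:L2} we obtain
\[
|S(Y,0)-\PP(\Phi,t)|^2=|\Psi^0_N(s_Y)|^2\ll r^2M_0^2\,m(t)/Y.
\]
Since $r\le Q^6$, this proves (ii) with $J=J_0+6$.

\subsection{Properties of the period}
By \eqref{eq:W} the vector $\varphi$ is fixed by $\mathsf a(U)$, so $\PP(\Phi,t)$ depends only on $tU$. For $u\in\mathcal U$ we have
\[
\mathsf a(u^2)^{-1}=u^{-1}\operatorname{diag}(u^{-1},u).
\]
The second factor lies in $\SL_2(\A)$ and is absorbed by the measure. The first acts by $\omega(\Nm u)^{-1}=\omega(u)^{-3}$. This proves the first claim in (iii).

Suppose that $f$ is holomorphic of weight $k\ge1$ and that $K$ is totally real. Fixing the finite component of the vector, the period defines a continuous functional on the smooth vectors of $\pi_\infty^{\otimes3}$, invariant under the diagonal $\SL_2(\R)$. We recall why such a functional is zero (cf.\ \cite{Pra}). The restriction of $\pi_\infty$ to $\SL_2(\R)$ is $D^+\oplus D^-$, where $D^\pm$ has weights $\pm k,\pm(k+2),\dots$. The functional vanishes on vectors of non-zero weight, and hence on $(D^+)^{\otimes3}$ and $(D^-)^{\otimes3}$. The module $D^-$ is generated by a vector $v_{-k}$ of weight $-k$. By invariance, the functional on $D^+\otimes D^+\otimes D^-$ is determined by its values on $D^+\otimes D^+\otimes v_{-k}$, where all weights are at least $k$. So it vanishes there as well, and the remaining cases are symmetric. \qed

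\section{Proofs of Theorems \ref{thm:main}, \ref{thm:asymp}, and \ref{thm:sharp}}

\subsection{Proof of Theorem \ref{thm:asymp}}
We may assume that $\sigma:=\theta+\eps<1/2$. Put $Y=ZB$. We sum the identity of Proposition \ref{prop:dec}(i) over $y$ and apply Proposition \ref{prop:horo} for each $t\in\TT$. By parts (i) and (ii) of the latter,
\[
S(Y,0)-\PP(\Phi_t,t)\ll M\min\{1,(m(t)/Y)^{1/2}\}\le M\,(m(t)/Y)^{1/2-\sigma},
\]
where $M\ll Q^{O(1)}\|w\|_{C^J}$ uniformly in $t$. By Proposition \ref{prop:dec}(ii) we get
\begin{equation}\label{eq:final}
\sum_{y\in\Z^2}\lambda(|C(y)|)\,w(\tfrac yB)=\kappa B^{3/2}+O_\eps\bigl(Q^{O(1)}\|w\|_{C^J}B^{1+\theta+\eps}\bigr),
\end{equation}
where $\kappa$ is the absolutely convergent series
\[
\kappa=Z^{3/2}\sum_{t\in\TT}b(t)\,\|t\|^{1/2}\,\PP(\Phi_t,t).
\]

If $f$ is holomorphic and $C$ has positive discriminant, then $K$ is totally real and every term vanishes by Proposition \ref{prop:horo}(iii). If $\omega^3$ is not principal, there is a $u\in\mathcal U$ with $\omega(u)^3\neq1$, since the level of $f$ divides $q$. We rearrange the series by the permutation attached to $u^2$ in Proposition \ref{prop:dec}(iii). Proposition \ref{prop:horo}(iii) then gives $\kappa=\omega(u)^{-3}\kappa$, so that $\kappa=0$. \qed

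\subsection{Proof of Theorem \ref{thm:main}}
As noted in Section \ref{sec:cubic}, the pair is not exceptional. We have $\theta=0$, and $\omega^3=(\frac d\cdot)$ is not principal. Hence \eqref{eq:final} holds with $\kappa=0$, and the dependence on the parameters follows from \eqref{eq:Q}. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
The trace form is non-degenerate, so for any $\alpha\in\R^2$ there is an $x\in K_\infty$ with $\alpha\cdot y=\Tr(\nu(y)x)$ for all $y$. Proposition \ref{prop:dec} with $\sigma=1/2$ and Proposition \ref{prop:horo}(i) give
\[
\sum_{y\in\Z^2}\lambda(|C(y)|)\,w(\tfrac yB)\,e(\alpha\cdot y)\ll Q^{O(1)}\|w\|_{C^J}B^{3/2},
\]
uniformly in $\alpha$. We take $B=2(B_1+B_2)$ and a fixed $w$ equal to $1$ on $[-1/2,1/2]^2$, and insert
\[
\one_{1\le y_i\le B_i}=\int_0^1e(zy_i)\sum_{1\le n\le B_i}e(-zn)\d z.
\]
The inner sum has $L^1$-norm $O(\log B_i)$, which gives the bound. The last claim follows from \eqref{eq:Q}. \qed

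\end{document}
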